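\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\P{\mathbb P}
\def\O{\mathcal O}\def\m{\mathfrak m}\def\B{\mathcal B}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{A UNIVERSALITY THEOREM FOR DUAL GRAPHS OF HYPERSURFACE SINGULARITIES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem of recognizing the dual graphs of isolated hypersurface singularities in $\C^3$. We show that it is universal, already when the link is a rational homology sphere. For every affine variety $V$ over $\Q$ there is a tree of rational curves such that, as one runs through all hypersurface singularities with this graph, the positions of certain crossing points on one exceptional curve fill a Zariski dense subset of $V$. For general graphs the problem is decidable, but the solvability of polynomial systems reduces to it in polynomial time, so it is NP-hard. In contrast, for each value of the geometric genus the hypersurface graphs form a finite, computable list of series.
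\end{abstract}

\section{Introduction}

Let $(X,0)$ be a normal complex surface singularity. Each of its resolutions has a dual graph $G$, whose vertices are the exceptional components $E_i$, weighted by $e_i=-E_i^2$ and by their arithmetic genera $p_i$. The graph of the minimal good resolution carries the same information as the oriented link \cite{N}, and every connected negative definite graph comes from some singularity \cite{G}. Call $G$ a \emph{hypersurface graph} if it comes from an isolated singularity $\{f=0\}\subset\C^3$. The following problem was studied by Yau \cite{Y} and Laufer \cite{L87}, and it motivated the work of Popescu-Pampu and Seade \cite{PS}:

\medskip
\emph{Which graphs are hypersurface graphs?}
\medskip

A hypersurface graph is \emph{numerically Gorenstein}: its anticanonical cycle is integral. It is proved in \cite{PS} that, on minimal resolutions, such a cycle takes finitely many values once the underlying graph and the genera are fixed. Popescu-Pampu \cite{P} later showed that integrality suffices for the existence of a Gorenstein structure. Moreover, the crossing points on the exceptional curves may then be placed arbitrarily.

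For hypersurfaces there are partial answers. Laufer listed the graphs with geometric genus $p_g=1$ \cite{L77}, and he bounded the multiplicity in terms of the graph \cite{L87}. Much of the later theory concerns trees of rational curves, that is, links which are rational homology spheres. There one hopes to read equations from the graph, as Neumann and Wahl \cite{NW} do for splice type singularities and Braun and N\'emethi \cite{BN} do for Newton non-degenerate ones. The examples of \cite{LMN} showed that the splice equations do not cover all hypersurfaces with such links.

Our main theorem says that, even on these trees, the hypersurface condition is as complicated as algebraic geometry over $\Q$ (see Theorem \ref{main}):

\medskip
\noindent\emph{Let $V$ be an affine variety, defined and irreducible over $\Q$. There is a tree of rational curves $G$, with a vertex $E$ and some distinguished edges at $E$, which has the following property. As $X$ runs through all hypersurface singularities with graph $G$, the cross-ratios of the corresponding points of $E\simeq\P^1$ run through a Zariski dense subset of $V$.}
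\medskip

For instance, a rational homology sphere may force any given number field into the coefficients of its equations. For general graphs we show that the recognition problem is solvable but hard (Theorems \ref{hard} and \ref{algo}):

\medskip
\noindent\emph{There is an algorithm which decides whether a graph is a hypersurface graph. The problem of deciding whether a system of polynomial equations over $\Z$ has a complex solution reduces to this one in polynomial time.}
\medskip

So no criterion testable in polynomial time characterizes hypersurface graphs, unless $\mathrm P=\mathrm{NP}$. A classification like Laufer's nevertheless exists in every genus (Theorem \ref{series}):

\medskip
\noindent\emph{For each $g\ge1$, the minimal graphs of hypersurface singularities with $p_g=g$ are exactly those obtained from a finite, computable list by lengthening certain strings of $(-2)$-curves, arbitrarily and independently.}
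\medskip

The universality statements are in the tradition of Mn\"ev \cite{Mn} and Vakil \cite{V}. Transferring properties of plane curves to surface singularities is an idea of Luengo \cite{Lu}, and Sec.~3 applies it to line arrangements. That method does not give trees, because the intersections of the lines create cycles in the graph. For the main theorem we put the equations on a single cuspidal curve, by means of a tower of hypersurfaces which imitate cyclic coverings. The main point is to prove that \emph{every} hypersurface with the same graph satisfies these equations. Here we use the approximate roots of Abhyankar and Moh \cite{AM}.

Sec.~2 contains the background. In Sec.~3 we give the examples which prove hardness. The trees are constructed in Sec.~4, and the main theorem is proved in Sec.~5. Sec.~6 contains the algorithm and the finiteness results, and ends with some questions.

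\section{Dual graphs, maximal cycles and initial forms}

We identify the vertices of a graph with the components of the exceptional divisor. We write $Z_B$ for the coefficient of $B$ in a cycle $Z$, and $\nu_B$ for the order of vanishing along $B$. A function $\phi$ has the cycle $Z(\phi)=\sum\nu_B(\phi)B$. The anticanonical cycle $Z_K$ is defined by $Z_K\cdot B=-K\cdot B$ for all $B$. A cycle $Z$ is \emph{anti-nef} if $Z\cdot B\le0$ for all $B$. Negative definiteness implies:

\medskip
\noindent(N) \emph{Let $U$ be a set of components. If $W\cdot B\le0$ for all $B\in U$, and $W_B\ge0$ for all $B\notin U$ which meet $U$, then $W_B\ge0$ for all $B\in U$.}
\medskip

The maximal cycle $Z_{\max}$ is the minimum of $Z(\phi)$ for $\phi$ in the maximal ideal $\m$. The multiplicity of $X$ is at least $-Z_{\max}^2$, with equality exactly when $\m\O=\O(-Z_{\max})$ on the resolution \cite{W}. In that case the exceptional divisor has a morphism $\psi$ onto the projectivized tangent cone, and $\psi^*\O(1)$ has degree $-Z_{\max}\cdot B$ on $B$.

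The following is a form of Laufer's bound on the multiplicity \cite{L87}.

\begin{lemma}\label{laufer}
Let $X$ be a hypersurface singularity of multiplicity $m$, and let $Y$ be its blow-up at $0$. If $B$ appears on the minimal resolution, then $(Z_K)_B\ge(m-2)(Z_{\max})_B$. If equality holds and $B$ maps onto a curve of $Y$, then $Y$ is smooth at the general point of this curve.
\end{lemma}

\begin{proof}
By adjunction, a generator of $\omega_X$ generates $\omega_Y((m-2)H)$, where $H$ is the exceptional Cartier divisor. On the minimal resolution of the normalization of $Y$, write $Z_K=(m-2)Z_{\max}+\Delta$. The image of $\Delta$ on the normalization is the conductor, and $\Delta$ is anti-nef on the curves contracted in $Y$. So $\Delta\ge0$ by (N). If $\Delta_B=0$, then $B$ is not in the conductor.
\end{proof}

\begin{lemma}\label{rigid}
Consider a resolution of a hypersurface singularity $X$, and an anti-nef integral cycle $Z$ with $m:=-Z^2\ge3$. Suppose that:

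$\bullet$ some component $\Lambda$ has $Z_\Lambda=1$, $Z\cdot\Lambda<0$ and $(Z_K)_\Lambda=m-2$;

$\bullet$ $(Z_{\max})_B\ge Z_B$ whenever $Z\cdot B<0$.

\noindent Then $X$ has multiplicity $m$ and $\m\O=\O(-Z)$. At the general point of $\psi(\Lambda)$ the blow-up of $X$ is smooth and the tangent cone is reduced.
\end{lemma}

\begin{proof}
By (N), $Z_{\max}\ge Z$. So the multiplicity $m'$ satisfies $m'\ge-Z_{\max}^2\ge m$, and the last inequality is strict unless $Z_{\max}=Z$.

Suppose that $\Lambda$ is contracted to a point of the minimal resolution. Write $Z$ as the pull-back of its image plus a cycle $W$. Over that point $W$ is anti-nef, and it is non-zero because $Z\cdot\Lambda<0$. So both summands contain $\Lambda$, which contradicts $Z_\Lambda=1$.

Hence Lemma \ref{laufer} applies to $\Lambda$ and gives $m-2\ge m'-2$. All our inequalities are therefore equalities, and the conclusions follow.
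\end{proof}

Suppose now that the resolution is good and that its graph is a tree. Fix a component $A$. Let $\hat A$ be the rational cycle with coefficient $1$ on $A$ which is orthogonal to all other components, and put $\delta_A=-\hat A^2$. Since $Z-Z_A\hat A$ is orthogonal to $\hat A$, every cycle $Z$ satisfies
\begin{equation}\label{delta}
Z_A^2\,\delta_A\le-Z^2 .
\end{equation}
If a component $B$ crosses $A$ at $t$, the \emph{branch} at $t$ is the connected component of $G\setminus A$ containing $B$. We put
\[
\lambda_t=\hat A_B,\qquad c_t=(Z_K)_B-\big((Z_K)_A-1\big)\lambda_t .
\]
At the other points of $A$ the branch is empty and $\lambda_t=c_t=0$. These numbers depend only on the graph. Blow-ups change neither $c_t$ nor the class of $\lambda_t$ modulo $\Z$. If the branch is a chain of determinant $n$ attached by one end, then $\lambda_t$ has denominator $n$.

Take coordinates $(u,v)$ at $t$ with $A=\{v=0\}$. For a meromorphic function $\phi$ with $\nu_A(\phi)=k$, define
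\[
\ord_t(\phi)=\ord_{u=0}\big((\phi/v^k)|_A\big)-k\lambda_t .
\]
This is additive in $\phi$, and it depends only on the initial form $\ini\phi$ for $\nu_A$. Clearly
\begin{equation}\label{sum}
\ord_t(\phi)\equiv-\nu_A(\phi)\lambda_t \pmod\Z,\qquad
\sum_{t\in A}\ord_t(\phi)=\nu_A(\phi)\,\delta_A .
\end{equation}
Apply (N) to $Z(\phi)-k\hat A$. It shows that $\ord_t(\phi)\ge0$ if $\phi$ is holomorphic near $t$ and its branch. Equality holds if, moreover, the strict transform of $\{\phi=0\}$ avoids both.

\begin{lemma}\label{cond}
Let $X=\{f(x,y,z)=0\}$. Suppose that $z$ generates $\m\O$ near $t$ and its branch, and that $x_1=x/z$ is not constant on $A$. Then
\[
\ord_t(\partial f/\partial y)-\ord_t\big(d(x_1|_A)\big)=c_t .
\]
\end{lemma}

\begin{proof}
We have $\ord_t(z)=0$. The form $(dx\wedge dz)/(\partial f/\partial y)$ has divisor $-Z_K$. Also
\[
dx\wedge dz=z^2\,dx_1\wedge\frac{dz}z=z^2\Big(\nu_A(z)\frac{\partial x_1}{\partial u}+O(v)\Big)\frac{du\wedge dv}{v}.
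\]
Comparing the two gives the formula.
\end{proof}

The last lemma of this section belongs to the theory of key polynomials and approximate roots \cite{Mc,AM}. We prove the version that we need. The associated graded ring of a valued field $K$ is denoted by $\gr K$.

\begin{lemma}\label{key}
Let $K$ be complete for a discrete valuation $\nu$ of residue characteristic $0$, and let $\B\subset K$ be a $\Q$-subalgebra. Let $P\in\B[Y]$ be monic and irreducible over $K$, with a root $\theta$. There are initial forms $w_1,\dots,w_s$ of elements of $\B[\theta]$ with the following properties. Put $R_0=\gr K$ and $R_j=R_{j-1}[w_j]$. Let $P_j$ be the minimal polynomial of $w_j$ over $R_{j-1}$, and $n_j$ its degree. Then:

{\bf a)} $n_j\ge2$ and $R_s=\gr K(\theta)$;

{\bf b)} $\ini P'(\theta)=\prod_jP_j'(w_j)$;

{\bf c)} the initial form of any element of $\B[\theta]$ is a linear combination of the monomials $\prod w_j^{b_j}$ with $0\le b_j<n_j$, whose coefficients are initial forms of elements of $\B$.
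\end{lemma}

\begin{proof}
Let $\rho_1<\dots<\rho_s$ be the valuations of the differences of distinct roots. A \emph{$j$-cluster} is the set of roots in a disc $\nu(Y-\theta')\ge\rho_j$ centered at a root $\theta'$. The $(s+1)$-clusters are the singletons. The Galois group permutes the $j$-clusters transitively. Let $D_j$ be their number, and put $n_j=D_{j+1}/D_j\ge2$.

Let $\theta_j$ be the barycenter of the $j$-cluster of $\theta$. It lies in the corresponding disc. So $K_j=K(\theta_j)$ is the fixed field of the stabilizer of this cluster; it has degree $D_j$ and is contained in $K_{j+1}$. Let $\Psi_j$ be the minimal polynomial of $\theta_j$, and put $\pi_j=\ini\Psi_j'(\theta_j)$.

The $n_j$ conjugates $c$ of $\theta_{j+1}$ over $K_j$ have mutual differences of valuation $\rho_j$. Hence $\nu(c-\theta_j)=\rho_j$, and the forms $\ini(c-\theta_j)$ are distinct. Therefore
\[
w_j:=\ini\Psi_j(\theta)=\pi_j\,\ini(\theta_{j+1}-\theta_j)
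\]
has $n_j$ distinct conjugates over $\gr K_j$, and so it generates $\gr K_{j+1}$. Furthermore
\[
P_j'(w_j)=\pi_j^{n_j-1}\prod_{c\ne\theta_{j+1}}\ini(\theta_{j+1}-c)=\pi_{j+1}/\pi_j .
\]
This proves a) and b).

We now replace $\Psi_j$ by a polynomial over $\B$. Take initial forms for the Gauss valuation $\nu_j$ of the disc $\nu(Y-\theta_j)\ge\rho_j$, and put $T=\ini(Y-\theta_j)$. This disc has $D_j$ disjoint conjugates. So a polynomial over $K$ of degree $<D_j$ has no zero in it, and its initial form does not involve $T$. Call a monic $\Phi\in K[Y]$ of degree $D_j$ \emph{good} if its initial form is $\pi_jT$. Then $\Psi_j$ is good, and every good $\Phi$ has $\ini\Phi(\theta)=w_j$.

For a good $\Phi$, expand $P=\Phi^M+a_1\Phi^{M-1}+\cdots$ with $\deg a_i<D_j$. The initial forms of the terms have distinct degrees in $T$. That of $P$ has degree $M$ and no term in $T^{M-1}$, because $\theta_j$ is the barycenter. So $\nu_j(a_1)>\nu_j(\Phi)$, and $\Phi+a_1/M$ is good. This substitution lowers $\deg a_1$. We thus reach a good $\Phi_j$ with $\deg(P-\Phi_j^M)<(M-1)D_j$. Its coefficients are polynomials over $\Q$ in those of $P$, so $\Phi_j\in\B[Y]$.

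The products $\prod\Phi_j(\theta)^{b_j}$ with $0\le b_j<n_j$ form a $\B$-basis of $\B[\theta]$. Their initial forms are linearly independent over $\gr K$, which gives c).
\end{proof}

\section{Examples}

An \emph{abstract arrangement} $\mathcal L$ consists of $d\ge3$ ``lines'' and of some sets of at least two lines, called ``points'', such that any two lines belong to exactly one point. It is \emph{realizable} if there are $d$ distinct lines in $\P^2(\C)$ with exactly these multiple points. Let $G(\mathcal L)$ be the incidence graph of its lines and points, weighted as follows:
\[
\text{a line of valency }v:\ e=v+1,\ p=0;\qquad
\text{a point of valency }r:\ e=r,\ p=\tbinom{r-1}2 .
\]
The reduced cycle $Z$ has intersection number $-1$ with the lines and $0$ with the points. So the graph is negative definite and $-Z^2=d$. One checks that $Z_K$ has coefficient $d-2$ on the lines and $d+r-4$ on the points. Thus $G(\mathcal L)$ is always minimal and numerically Gorenstein.

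\begin{proposition}\label{lines}
$G(\mathcal L)$ is a hypersurface graph if and only if $\mathcal L$ is realizable.
\end{proposition}

\begin{proof}
Let $l_1,\dots,l_d$ be linear forms realizing $\mathcal L$. Let $z$ be a linear form which vanishes at no multiple point $P$, and let $r_P$ be the number of lines through $P$. Put
\[
f=l_1\cdots l_d+\sum_Pz^{2r_P}\prod_{j\notin P}l_j .
\]
The blow-up of $\{f=0\}$ is smooth away from the points $P$. In the chart where $z$ defines the exceptional divisor, its equation is $\prod l_j+\sum z^{r_P}\prod_{j\notin P}l_j=0$. At $P$, the term indexed by $P'\ne P$ has order at least $r_P+1$. So the tangent cone at $P$ is the cone over a smooth plane curve of degree $r_P$. Blowing up the points $P$ gives a good resolution with graph $G(\mathcal L)$.

Conversely, suppose that a hypersurface singularity has this graph. Lemma \ref{rigid} applies to $Z$ with any line as $\Lambda$. So $\psi$ maps the $d$ line components to $d$ distinct lines and contracts the other components, and the blow-up is normal. The fibres of $\psi$ are therefore connected. Hence a contracted component is a whole fibre, and its image lies exactly on the lines which it meets.
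\end{proof}

\begin{theorem}\label{hard}
From a finite system of polynomial equations over $\Z$ one can construct, in polynomial time, a graph which is a hypersurface graph if and only if the system has a complex solution. In particular, recognizing hypersurface graphs is NP-hard, even with weights written in unary.
\end{theorem}

\begin{proof}
We use von Staudt's constructions, as in \cite{Mn}, taking care to avoid accidental incidences. We may assume that the equations are of the forms $x_i=1$, $x_i+x_j=x_k$ and $x_ix_j=x_k$, and that the first form occurs.

Substitute $x_i=X_i+X_i'$. For each equation $x_ix_j=x_k$, introduce unknowns $U,U',V,V'$ and four unknowns for the products $UV,UV',U'V,U'V'$. Replace the equation by the definitions of these products and by
\[
U+U'=X_i+X_i',\qquad V+2V'=X_j+X_j',
\]
\[
UV+2UV'+U'V+2U'V'=X_k+X_k' .
\]
Each linear equation now reads $T_1+\dots+T_a=T_1'+\dots+T_b'$ with $a,b\le6$, where the terms are unknowns or the constant $1$. With new unknowns $\sigma_1,\dots,\sigma_7$, rewrite it as
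\[
\sigma_1+T_1+\sigma_2+T_2+\dots+\sigma_7=\sigma_7+T_1'+\sigma_6+T_2'+\dots+\sigma_1,
\]
omitting the missing $T$'s. Introduce one unknown for each partial sum, the two totals sharing the same one.

The new system consists of equations $a+b=c$ and $ab=c$, and it is solvable exactly when the old one is. In that case it has a solution whose entries are pairwise distinct and different from $0$ and $1$. Indeed, fix the $x_i$ and take the $X_i,U,V,\sigma_l$ generic. The unknowns which involve no $\sigma_l$ are non-constant polynomials with distinct leading forms. Two partial sums which involve the same $\sigma_l$ differ by a single non-zero term.

Now regard the unknowns and $0,1,\infty$ as slopes, that is, as points of the line at infinity $\ell$. To the equations $a+b=c$ and $ab=c$, attach respectively the quadrangles with vertices
\[
(0,0),\ (1,0),\ (1,a),\ (0,-b)\qquad\text{and}\qquad(1,0),\ (1/b,0),\ (0,-a),\ (0,-1).
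\]
Their six sides have slopes $\infty,\infty,0,a,b,c$ and $0,\infty,1,a,b,c$. Let $\mathcal L$ consist of $\ell$ and six lines for each equation. It has one point on $\ell$ for each slope symbol and four triple points for each equation. All remaining pairs of lines are double points.

A solution with distinct entries realizes $\mathcal L$, once each quadrangle has been moved by a general translation. Conversely, given a realization, normalize the points $0,1,\infty$ of $\ell$. Each quadrangle has the displayed form up to translation and homothety, so the slopes solve the system. Proposition \ref{lines} concludes the proof.
\end{proof}

\section{Towers of hypersurfaces}

Put $\gamma(r)=(r,r^3)$. Call a finite set $S\subset\C^*$ \emph{balanced} if $|S|$ is even and $\sum_{r\in S}\gamma(r)=0$. By Newton's identities,
\begin{equation}\label{newton}
\sum_{r\in S}\gamma(r)=0\iff\prod_{r\in S}(1-r\tau)\in\C[\tau^2,\tau^5].
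\end{equation}
A \emph{configuration} consists of balanced sets $S_1,\dots,S_L$ and distinct primes $q_1,\dots,q_L\ge7$, with product $Q$, such that:

\medskip
(C1) at least $3Q$ points belong to all the sets $S_j$;

(C2) each $S_j$ has two \emph{private} points, which belong to no other $S_i$.
\medskip

We attach a hypersurface to each configuration. Write $h_j(\tau)=\prod_{r\in S_j}(1-r\tau)$. A \emph{curvette} is a smooth germ of curve transversal to the exceptional divisor at a smooth point.

We start from the surface $X_1=\{g_1=0\}$, where
\[
g_1=y^2-(x^5-z^{10})(z^7-x^{14}).
\]
Blow up the origin of the $(x,z)$-plane, then the points $x=0$ and $z=0$ of the exceptional curve, and take the normalized double covering. Its exceptional curve is a chain $C,E,F$ of rational curves. Its singular points are five $A_1$ points on $C$ and seven on $F$. The function $\tau=y/(x^2z^4)$ is a coordinate on $E$, and on $E$ we have $\tau^2=x/z$ and $\tau^5=y/z^6$. The curve $E$ meets $C$ at $\tau=0$ and $F$ at $\tau=\infty$. For each $r\in\bigcup S_j$, blow up the point $\tau=1/r$ of $E$, creating a curve $E_r$. Call the resulting surface $Y_1$. The strict transforms of $x=0$ and $z=0$ are curvettes on $C$ and $F$ respectively.

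By (\ref{newton}), $h_j$ is a combination of monomials $(\tau^2)^i(\tau^5)^\epsilon$ with $\epsilon\in\{0,1\}$. Let $\tilde h_j$ be the same combination of the monomials $(x/z)^i(y/z^6)^\epsilon$. For a large integer $k$ and general constants $a_j,b_j$, define the polynomials
\[
H_j^0=z^k\tilde h_j+a_jz^{k+1}+b_jx^{2k-|S_j|/2}.
\]
The orders of vanishing on $Y_1$ are as follows.
\[
\begin{array}{c|cccc}
&E&E_r&C&F\\ \hline
x&1&1&4&2\\
z&1&1&2&4\\
y&6&6&17&19\\
H_j^0&k&k\text{ or }k+1&2k&4k-|S_j|
\end{array}
\]
Indeed, near $C$ the function $H_j^0/z^k$ is a unit. On $E$ it restricts to $h_j$, and its zero set passes through each root of $h_j$ with a general tangent. At $E\cap F$ the highest term of $z^k\tilde h_j$ dominates. On $F$, the function $H^0_j/x^{2k-|S_j|/2}$ restricts to $\mathrm{const}\cdot(z/x^2)^{k-|S_j|/2}+b_j$. So the strict transform of $H_j^0=0$ is reduced and consists of curvettes on $F$ and on the $E_r$ with $r\in S_j$. The curvettes of $x,z,H_1^0,\dots,H_L^0$ are pairwise disjoint.

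Now define successively
\[
H_j=H_j^0\prod_{i=1}^{N_j}(z-c_{ji}x^2),\qquad g_{j+1}=g_j^{q_j}-H_j,\qquad X_{j+1}=\{g_{j+1}=0\}.
\]
The constants $c_{ji}$ are general, and each $N_j$ is large with respect to all the previous choices. We also require that $K_j=k+N_j$ satisfy
\[
q_j\nmid K_j(K_j+1)(4K_j-|S_j|).
\]
This excludes at most three residues. It ensures that $q_j$ divides none of the orders of $H_j$ on the exceptional components of $Y_1$.

\begin{lemma}\label{cover}
Let $X=\{g=0\}$ be an isolated singularity on which $H^0xz\phi_1\cdots\phi_l$ has a reduced zero divisor, and let $q$ be a prime. For $N$ large and $c_i$ general, put $H=H^0\prod_{i=1}^N(z-c_ix^2)$. Then
\[
X'=\{g^q=H\}\subset\C^3\quad\text{and}\quad X''=\{g=0,\ w^q=H\}\subset\C^4
\]
are isolated singularities. They have good resolutions with the same graph, on which $x,z,\phi_1,\dots,\phi_l$ have the same cycles and the same intersections of their strict transforms with the components.
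\end{lemma}

\begin{proof}
Take a smooth modification $\pi$ of $\C^3$ for which $D=\pi^{-1}(0)$ is a divisor. Let $Y$ be the strict transform of $X$. We choose $\pi$ so that, near $Y\cap D$, it is an isomorphism outside $D$, the ideal $(z,x^2)$ is principal, and $gH^0xz\prod\phi_i$ has normal crossings. By Bertini's theorem, the last property persists after multiplication by the general members $z-c_ix^2$.

Let $\eta$ be a local equation of $Y$. For $N$ large, $H$ vanishes to higher order than $g^q$ along each component of $D$. So the strict transform of $X'$ has an equation $\eta^q=\vartheta$, where $\vartheta$ vanishes on $D$. It therefore meets $D$ exactly in $Y\cap D$. At such a point there are coordinates $(u,v,\eta)$ in which $\vartheta$ and all the given functions are units times monomials in $u,v$. Outside $D$ the zeros of $\vartheta$ are simple, so $X'$ is isolated.

The pull-back of $X''$ to $Y$ has the same normalization as $\eta^q=\vartheta|_Y$. Both surfaces are thus locally isomorphic to $\eta^q=u^\alpha v^\beta$. Consider an exceptional curve $\{u=0\}$ of $Y$. If $q\nmid\alpha$, both normalizations contain one copy of it. If $q\mid\alpha$, both contain the covering defined by the $q$-th root of the restriction of $\vartheta/u^\alpha$. So their exceptional curves are identified, compatibly with the local toric models. Resolve these models in the same way on both sides. The self-intersections also agree, because the divisor of $x$ determines them.
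\end{proof}

\begin{lemma}\label{tower}
For $1\le j\le L+1$, the singularity $X_j$ is isolated. It has a modification $Y_j$ with the following properties.

{\bf a)} The exceptional curve consists of smooth rational curves $C,E,F,E_r$, which meet as on $Y_1$. At each point, the surface with its exceptional curve is locally toric.

{\bf b)} The orders of $x,z,H_j^0,\dots,H_L^0$ are $q_1\cdots q_{j-1}$ times those on $Y_1$. Their strict transforms are disjoint reduced curvettes, distributed as on $Y_1$. On $E$, the function $x/z$ has degree $2$ and its only pole is $E\cap F$.

{\bf c)} Away from $E$, the curve $F$ contains seven cyclic quotient points of order $2$, and at least $N_i$ of order $q_i$ for each $i<j$.
\end{lemma}

\begin{proof}
Assume the statement for $j$. By b), $z/x^2$ is a morphism near the exceptional curve of $Y_j$. It has degree one on $F$ and is constant on the other components. So the $N_j$ general members of the pencil are curvettes on $F$.

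Consider the normalized covering $w^{q_j}=H_j$ of $Y_j$. It is totally ramified along every exceptional component, because $q_j$ divides none of the orders of $H_j$. This gives a) and b) for the covering. In a toric chart, the order of the quotient point is multiplied by $q_j$ if both boundary curves are branched, and is unchanged if only one is. This gives c).

These properties can be read from a good resolution graph decorated with the divisors of the given functions. Blow-ups and blow-downs of such a graph can be carried out on any surface which has it. So Lemma \ref{cover} transfers the properties to $X_{j+1}$.
\end{proof}

The last step adds a reduced line to the tangent cone. This is what will make the multiplicity rigid. It is a variant of the Iomdin series, whose graphs are studied in \cite{NS}. Below, $[\,\cdot\,]$ equals $1$ if the enclosed statement is true and $0$ otherwise.

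\begin{proposition}\label{model}
For $N$ large, $f=zg_{L+1}+x^N$ defines an isolated singularity $X$ of multiplicity $m=2Q+1$. It has a good resolution whose graph $G$ is a tree of rational curves and on which $\m\O=\O(-Z)$. There are components $E,F,\Lambda$ with the following properties.

{\bf a)} $Z\cdot E=-2$, $Z\cdot\Lambda=-1$, and $Z\cdot B=0$ for all other $B$. Moreover $Z_E=Q$, $Z_F=2Q$, $Z_\Lambda=1$ and $(Z_K)_\Lambda=m-2$.

{\bf b)} $F$ lies on the path from $E$ to $\Lambda$, and $\nu_F(z)=4Q$. The strict transform of $z=0$ meets only the branch of $F$ which contains $\Lambda$. For each prime $q\mid2Q$, at least $3q$ points $t\in F$ have $\lambda_t$ of denominator $q$.

{\bf c)} There is a coordinate $\tau$ on $E$ such that $\psi|_E=(\tau^2:0:1)$ and the point $t_\infty=\{\tau=\infty\}$ leads to $F$. Let $t_0$ and $t(r)$ be the points $\tau=0$ and $\tau=1/r$. Put $\varepsilon_j(t)=[\,t\in t(S_j)\,]$ and $\beta_j=QK_j/q_j$. Then for all $t\ne t_\infty$,
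\begin{equation}\label{lambda}
Q\lambda_t\in\Z,\qquad-\beta_j\lambda_t\equiv\frac{\varepsilon_j(t)}{q_j}\pmod\Z,
\end{equation}
\begin{equation}\label{ct}
c_t=4\,[t=t_0]+\sum_j\frac{q_j-1}{q_j}\,\varepsilon_j(t).
\end{equation}
\end{proposition}

\begin{proof}
The divisor $\{xzg_{L+1}=0\}$ has normal crossings outside the origin. Take an embedded resolution of it, with centers over the origin, which begins by blowing up the origin. Let $Y$ and $\Pi$ be the strict transforms of $X_{L+1}$ and $\{z=0\}$, with local equations $\eta$ and $\zeta$. We may assume that $Y$ dominates $Y_{L+1}$.

For $N$ large, the strict transform of $X$ has an equation $\eta\zeta=\vartheta$. Here $\vartheta$ is a unit times a monomial in the other components, and it vanishes on the whole exceptional divisor. So the exceptional curve of this surface is the union of those of $Y$ and $\Pi$. Both are trees of rational curves. They have exactly one common point, because $z$ has a single curvette on $Y_{L+1}$. At that point the surface is $\eta\zeta=u^\alpha$, and elsewhere it is smooth. Resolving that point, we obtain a tree $G$ of rational curves.

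On the part of $G$ coming from $Y$, the orders of $x$ and $z$ are those on $Y$. The strict transform of $z=0$ meets only the part coming from $\Pi$. Let $\Lambda$ be the first exceptional curve of $\Pi$. Then b) follows from Lemma \ref{tower}.

Write $\nu=\nu_E$, so that $\nu(x)=\nu(z)=Q$. On $X$ we have $\nu(g_{L+1})=(N-1)Q$ and $\nu(H_j)\ge QN_j$. From $g_j^{q_j}=H_j+g_{j+1}$, descending induction gives $\nu(g_j)\ge QN_j/q_j$. In particular $\nu(g_1)>12Q$, so $\ini(y^2)=\ini(x^5z^7)$. Hence $\tau=y/(x^2z^4)|_E$ satisfies $\tau^2=x/z$, and it is a coordinate by Lemma \ref{tower} b). Omitting ``in'' before $z$, we get
\[
\ini y=z^6\tau^5,\qquad(\ini g_j)^{q_j}=\ini H_j=z^{K_j}h_j(\tau),\qquad\nu(g_j)=\beta_j .
\]

The initial homogeneous form of $f$ is $zy^{2Q}$. The curve $\Lambda$ maps isomorphically to the reduced line $z=0$, which gives $Z_\Lambda=1$, $Z\cdot\Lambda=-1$ and $(Z_K)_\Lambda=m-2$. The curves $E$ and $\Lambda$ contribute $2Q$ and $1$ to $-Z^2=m$, so all other components are contracted by $\psi$. In particular $\psi(F)=\psi(t_\infty)=(1:0:0)$, and $Z_F=\nu_F(x)=2Q$. This proves a).

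For $t\ne t_\infty$, the function $z$ generates $\m\O$ near $t$ and its branch. So $\ord_t(z)=0$ and $\ord_t(g_j)=\varepsilon_j(t)/q_j$, and (\ref{sum}) gives (\ref{lambda}).

Finally, $\partial_yg_{j+1}=q_jg_j^{q_j-1}\partial_yg_j-\partial_yH_j$. The last term has order at least $QN_j$. The first has order $QK_j-\beta_j+\nu(\partial_yg_j)$, which is smaller when $N_j$ is large. By induction, $\partial f/\partial y$ has the same initial form as $zy\prod g_j^{q_j-1}$, up to a constant. Lemma \ref{cond} gives (\ref{ct}).
\end{proof}

\section{The main theorem}

By (\ref{lambda}) and (\ref{ct}), the points $t_\infty$, $t_0$ and $t(r)$ are crossing points. So they make sense on every resolution with graph $G$. Formulas (\ref{lambda}) and (\ref{ct}) remain true there, since $\lambda_t$ and $c_t$ depend only on $G$.

\begin{theorem}\label{balanced}
Let $G$ be the tree attached to a configuration, and let $X'$ be any hypersurface singularity which has a good resolution with graph $G$. Then its component $E$ has a coordinate $\tau$, with $\tau(t_\infty)=\infty$ and $\tau(t_0)=0$, such that the map $\sigma(r)=1/\tau(t(r))$ sends every $S_j$ to a balanced set.
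\end{theorem}

\begin{proof}
We call the singularity $X$ of Proposition \ref{model} the \emph{model}, and we keep the notation $Z$ for its maximal cycle.

\emph{Step 1: the multiplicity.} By (C1) and (\ref{lambda}), at least $3Q$ points of $E$ have $\lambda_t$ of denominator $Q$. Suppose that $\phi\in\m$ has $\nu_E(\phi)<Q$. Then $\ord_t(\phi)\ge1/Q$ at each of these points, so $\nu_E(\phi)\delta_E\ge3$ by (\ref{sum}). But (\ref{delta}) gives $Q\delta_E\le(2Q+1)/Q<3$, a contradiction.

Hence $(Z_{\max})_E\ge Q$, and Lemma \ref{rigid} applies. So $X'=\{f'=0\}$ has multiplicity $m=2Q+1$, and $\m\O=\O(-Z)$. Its tangent cone consists of the reduced line $\psi(\Lambda)$ and of a multiple of a different curve $\psi(E)$.

\emph{Step 2: the points at infinity.} Choose linear coordinates such that $\psi(\Lambda)=\{z=0\}$ and $(0:1:0)\notin\psi(E)$. Then $\nu_E(z)=Q$. The curve $F$ is contracted to a point of $\psi(\Lambda)$, so $\nu_F(z)>2Q$.

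We claim that $\nu_F(z)\ge4Q$. Otherwise some prime $q\mid2Q$ does not divide $\nu_F(z)$. Then Proposition \ref{model} b) and (\ref{sum}) give $\nu_F(z)\delta_F\ge3$. This is impossible, because $4Q\delta_F\le(2Q+1)/Q<3$ by (\ref{delta}).

Let $W$ be the cycle of $z$ on $X'$ minus the cycle of $z$ on the model. Then $W_E=0$ and $W_F\ge0$. Let $U$ be the connected component of $G\setminus\{E,F\}$ adjacent to both $E$ and $F$; it is empty if they meet. On the model the strict transform of $z=0$ avoids $U$, so $W\cdot B\le0$ for $B\in U$. By (N), $W_B\ge0$ for the component $B$ which crosses $E$ at $t_\infty$.

On the model, $z$ vanishes at $t_\infty$ to order $\nu_B(z)-Z_B=2$, as a section of $\O_E(-Z)$. So on $X'$ it vanishes there to order at least $2$. This line bundle has degree $2$, hence $t_\infty$ is the only zero.

Therefore $x_1=x/z$ has a double pole at $t_\infty$ and no other pole on $E$. After adding a multiple of $z$ to $x$, we have $x_1=\tau^2$ for an affine coordinate $\tau$ on $E\setminus\{t_\infty\}$. We do not yet know that $\tau(t_0)=0$. From now on $t$ denotes a point of $E\setminus\{t_\infty\}$, and $-t$ is the point with opposite coordinate. Near $t$ and its branch, $z$ generates $\m\O$, so $\ord_t(z)=0$.

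\emph{Step 3: the approximate roots.} Put $\B=\C[x_1][[z]]$ and $K=\C(x_1)((z))$. The series $z^{-m}f'(zx_1,zy_1,z)$ lies in $\C[x_1,y_1][[z]]$. Modulo $z$ it is monic of degree $2Q$ in $y_1$, up to a constant. By Weierstrass preparation it is a unit, constant modulo $z$, times a monic polynomial $P\in\B[y_1]$ of degree $2Q$.

Only $E$ lies over the curve $\psi(E)$. So $P$ is irreducible over $K$, and $K(\theta)$, where $\theta=y/z$, is the completion of the function field of $X'$ at $\nu_E$. This extension has ramification index $Q$ and residue extension $\C(\tau)/\C(\tau^2)$. The initial form of an element of $\B[\theta]$ is that of a polynomial in $x_1,\theta,z$. Hence it has $\ord_t\ge0$.

Take $w_1,\dots,w_s$ as in Lemma \ref{key}. Let $e_j$ be the index of the group of degrees of $R_{j-1}$ in that of $R_j$. Then $\prod e_j=Q$. The degree zero part of $R_j$ grows at exactly one step $j_*$. For $j\ne j_*$ we have $P_j(T)=T^{e_j}-w_j^{e_j}$.

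For $j=j_*$, write $h=w_j^{e_j}=\xi(\tau)u$ with $u\in R_{j-1}$ homogeneous, and put $\bar h=\xi(-\tau)u$. Then $P_j(T)=(T^{e_j}-h)(T^{e_j}-\bar h)$. Since $u^Q$ is a power of $z$ times a function of $\tau^2$, we have $\ord_t(u)=\ord_{-t}(u)$. So $\ord_t(\bar h)=\ord_{-t}(h)\ge0$, and the non-zero form $\Delta=h-\bar h$ satisfies
\begin{equation}\label{sym}
\ord_t(\Delta)=\ord_{-t}(\Delta)\ge0 .
\end{equation}
Lemma \ref{cond}, Lemma \ref{key} b) and (\ref{ct}) now give
\begin{equation}\label{star}
\sum_j(e_j-1)\ord_t(w_j)+\ord_t(\Delta)=[\tau(t)=0]+4\,[t=t_0]+\sum_i\frac{q_i-1}{q_i}\,\varepsilon_i(t).
\end{equation}
All the terms on the left are non-negative.

\emph{Step 4: their divisors.} Every integer $n$ is congruent modulo $Q$ to a unique sum $\sum b_i(n)\beta_i$ with $0\le b_i(n)<q_i$. By (\ref{sum}) and (\ref{lambda}), an initial form of degree $n$ has
\begin{equation}\label{frac}
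\ord_t\equiv\sum_i\frac{b_i(n)\,\varepsilon_i(t)}{q_i}\pmod\Z .
\end{equation}
Fix $i$. By (C2), there is a point $t$ with $\tau(t)\ne0$ which corresponds to a private point of $S_i$. There the right side of (\ref{star}) equals $(q_i-1)/q_i$. Exactly one index $j$ has $q_i\mid e_j$, and for it $q_i\nmid\deg w_j$. So $\ord_t(w_j)\ge1/q_i$ by (\ref{frac}). Then (\ref{star}) forces
\[
e_j=q_i,\qquad b_i(\deg w_j)=1 .
\]
It also forces $\ord_t$ to vanish on $\Delta$ and on every other $w_l$ with $e_l>1$. So $b_i$ vanishes on their degrees. Write $W_i$ for this $w_j$. Letting $i$ vary, we find that the $W_i$ are all the $w_j$ with $e_j>1$, and that
\[
\deg W_i\equiv\beta_i,\qquad\deg h=\deg\Delta\equiv0\pmod Q .
\]

Now let $t$ be arbitrary. By (\ref{frac}), $n_{it}=\ord_t(W_i)-\varepsilon_i(t)/q_i$ is a non-negative integer. Equation (\ref{star}) becomes
\[
\sum_i(q_i-1)\,n_{it}+\ord_t(\Delta)=[\tau(t)=0]+4\,[t=t_0].
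\]
The right side is at most $5$, and $q_i\ge7$. So all the $n_{it}$ vanish. Then (\ref{sym}) forces $\tau(t_0)=0$. Consequently $h$ is a power of $z$ times a polynomial $\xi_0(\tau)$ whose odd part is a multiple of $\tau^5$. Moreover, for some integer $k_i$,
\[
W_i^{q_i}=\mathrm{const}\cdot z^{k_i}\prod_{r\in S_i}\big(1-\sigma(r)\tau\big).
\]

\emph{Step 5: conclusion.} Apply Lemma \ref{key} c) to $W_i^{q_i}$, whose degree is divisible by $Q$. A monomial has degree divisible by $Q$ only if the exponent of each $W_l$ in it is divisible by $q_l$. Among the monomials of that lemma, this leaves only $1$ and $h$. Therefore
\[
\prod_{r\in S_i}\big(1-\sigma(r)\tau\big)\in\C[\tau^2]+\C[\tau^2]\,\xi_0\subset\C[\tau^2,\tau^5].
\]
By (\ref{newton}), $\sigma(S_i)$ is balanced.
\end{proof}

It remains to express arbitrary equations by balanced sets.

\begin{lemma}\label{encode}
Let $\xi_1,\dots,\xi_n\in\C\setminus\{0,1\}$ be distinct, and let $V$ be the Zariski closure over $\Q$ of $(\xi_1,\dots,\xi_n)$. There is a configuration containing $1,\xi_1,\dots,\xi_n$ with the following property. If an injective map $\sigma:\bigcup S_j\to\C^*$ sends every $S_j$ to a balanced set, then
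\[
\big(\sigma(\xi_1)/\sigma(1),\dots,\sigma(\xi_n)/\sigma(1)\big)\in V .
\]
Moreover, each of $1,\xi_1,\dots,\xi_n$ is distinguished from all other points by the sets $S_j$ which contain it.
\end{lemma}

\begin{proof}
Consider a finite set $U\subset\C^*$ and finitely many true relations $\sum n_r\gamma(r)=0$ on it, with $n_r\in\Z$. Say that they \emph{enforce} a condition if every injective map $\sigma:U\to\C^*$ which preserves them satisfies it. We put $\sigma(0)=0$. By taking unions, finitely many enforceable conditions can be enforced together.

The relation $\gamma(3r)-4\gamma(2r)+5\gamma(r)=0$ enforces $\sigma(2r)=2\sigma(r)$, because
\[
(4b-5a)^3-4b^3+5a^3=60(b-a)^2(b-2a).
\]
Next, we have
\[
\gamma(2r)-2\gamma(r)=(0,6r^3),\qquad\gamma(2r)-8\gamma(r)=(-6r,0).
\]
With an auxiliary point $r$ we may therefore cancel either coordinate of a sum. So we can enforce the preservation of any true relation $\sum n_rr=0$, and of any true relation $\sum n_rr^3=0$.

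Apply the identity
\[
24\,abc=\sum_{\epsilon,\epsilon'=\pm1}\epsilon\epsilon'(a+\epsilon b+\epsilon'c)^3
\]
to the triples $(a,b,1)$ and $(ab,1,1)$. It shows that we can enforce $\sigma(a)\sigma(b)=\sigma(ab)\sigma(1)$. Thus $\sigma/\sigma(1)$ can be made to preserve any finite list of sums and products. We apply this to the steps of evaluating equations of $V$ at $(\xi_1,\dots,\xi_n)$.

We now pass from relations to balanced sets. Every vector of $\C^2$ equals $\sum_{r\in S}\gamma(r)$ for a five-element set $S$ which is \emph{fresh}, meaning disjoint from $0$ and from all points used so far. Indeed, this sum depends only on the first three elementary symmetric functions of $S$, and the fifth may be taken general.

For $r\in U$, take fresh quintuples $S$ and $S'$ with sums $-\gamma(r)$ and $\gamma(r)$. The sets $\{r\}\cup S$ and $S\cup S'$ are balanced. If their images are balanced, then $\sigma(S)$ and $\sigma(S')$ have sums $-\gamma(\sigma(r))$ and $\gamma(\sigma(r))$. Twice any of our relations can be expressed by a balanced disjoint union of such quintuples. We obtain a finite list of balanced sets $R$ whose preservation implies the desired conclusion. Add the empty set to this list. For each $r\in\{1,\xi_1,\dots,\xi_n\}$, add two more sets $\{r\}\cup S$ as above; these will ensure the last assertion.

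Let $L$ be twice the length of the list, and choose the primes $q_j$. Let $T$ be a fresh union of pairs $\{r,-r\}$ with $|T|\ge3Q$. For each $R$ in the list, take two sets of the form $R\cup T\cup\{r,-r\}$, each with its own fresh pair. These are the $S_j$, and (C1) and (C2) hold.

Suppose that $\sigma$ sends both sets attached to $R$ to balanced sets. Then $\gamma(a)+\gamma(b)=\gamma(a')+\gamma(b')$, where $a,b,a',b'$ are the four distinct images of their private points. If $a+b\ne0$, this gives $ab=a'b'$ and hence $\{a,b\}=\{a',b'\}$, which is absurd. So $a+b=0$, and $\sigma(R\cup T)$ is balanced. Comparing with the case $R=\emptyset$ shows that $\sigma(R)$ is balanced.
\end{proof}

Every affine variety over $\Q$ satisfies the hypothesis on hyperplanes below after a rational translation.

\begin{theorem}\label{main}
Let $V\subset\C^n$ be defined and irreducible over $\Q$, and contained in no hyperplane $\xi_i=0$, $\xi_i=1$ or $\xi_i=\xi_j$ with $i\ne j$. There is a minimal good graph $G_V$ which is a tree of rational curves, with a vertex $E$ and $n+3$ edges at $E$ fixed by all its automorphisms, having the following property.

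For a singularity $X$ with graph $G_V$, send the first three corresponding points of $E$ to $0,\infty,1$, and let $\xi(X)\in\C^n$ be given by the others. Then
\[
\{\xi(X):X\text{ is an isolated hypersurface singularity in }\C^3\text{ with graph }G_V\}
\]
is a Zariski dense subset of $V$.
\end{theorem}

\begin{proof}
Let $\xi\in V$ be a generic point over $\Q$. Take the configuration of Lemma \ref{encode}, its tree $G$, and the minimal good graph $G_V$ obtained from $G$ by blowing down. We distinguish the points
\[
t_\infty,\ t_0,\ t(1),\ t(\xi_1),\dots,t(\xi_n).
\]
The component $\Lambda$ survives in $G_V$, by the proof of Lemma \ref{rigid}. So does $E$, which has at least three branches with $\lambda_t\notin\Z$. The distinguished branches survive as well: the first contains $\Lambda$, and the others have $c_t\ne0$.

A hypersurface singularity with graph $G_V$ acquires the graph $G$ after suitable blow-ups. By Theorem \ref{balanced} and Lemma \ref{encode}, its point $\xi(X)$ lies in $V$.

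Step 1 of the proof of Theorem \ref{balanced} characterizes $E$ and $\Lambda$ by means of the maximal ideal, whichever identification with $G_V$ is used. So the automorphisms of $G_V$ fix these vertices, and hence the edge $t_\infty$. Among the remaining edges at $E$, only $t_0$ has $\lambda_t\in\Z$ and $c_t\ne0$. The other distinguished edges are recognized by the denominators of $\lambda_t$, by the last assertion of Lemma \ref{encode}.

Finally, the model is defined by a polynomial $f$ and has $\xi(X)=\xi$. The conjugates of $f$ under field automorphisms of $\C$ have the same graph. They yield all the generic points of $V$, and these are Zariski dense.
\end{proof}

\begin{corollary}
For every number field $k$ there is an oriented rational homology sphere $M$ with the following properties. It is the link of a hypersurface singularity. Whenever a polynomial $f$ defines a singularity with link $M$, the field generated by the coefficients of $f$ contains a copy of $k$.
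\end{corollary}

\begin{proof}
Let $V$ be the set of conjugates of a primitive element of $k$ different from $0$ and $1$. By \cite{N}, the link determines $G_V$. An automorphism of $\C$ which fixes $f$ fixes $\xi(X)$. So $\xi(X)\in V$ lies in the field of coefficients of $f$.
\end{proof}

\section{The finiteness of the classification in each genus}

In this section $G$ is the graph of the \emph{minimal} resolution, which need not be good, as in \cite{PS}. We suppose that $G$ is numerically Gorenstein and is not a Dynkin diagram. Put $Z=Z_K$, $\kappa=-Z^2>0$ and $I_k=H^0(\O(-kZ))$. All the coefficients of $Z$ are positive. We use three known results.

\medskip
$\bullet$ $H^1(\O(-kZ))=0$ for $k\ge1$, by the vanishing theorem of \cite{GR}.

$\bullet$ A line bundle $\mathcal M$ with $\mathcal M\cdot B\ge2K\cdot B$ for all $B$ has no base points \cite[Theorem 3.1]{L83}. This applies to $\O(-2Z)$.

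$\bullet$ The Milnor number of a hypersurface singularity satisfies $1+\mu=12p_g-\kappa+\chi$, where $\chi$ is the Euler characteristic of the exceptional divisor \cite{Lmu}.
\medskip

Bounds on $p_g$ in terms of $\kappa$, like the one in the next lemma, go back to Chen--Ishii and Tomari (see \cite{CI}).

\begin{lemma}\label{bounds}
We have $I_5\subset\m^2$ and $p_g\le2\kappa$. If $X$ is a hypersurface and $G$ has $n$ vertices, then $\kappa\le\binom{2p_g+2}3$ and $\mu\le23\kappa+n$.
\end{lemma}

\begin{proof}
Two general elements $a,b\in I_2$ generate $\O(-2Z)$ near the exceptional divisor. The Koszul sequence
\[
0\to\O(-Z)\to\O(-3Z)^{\oplus2}\to\O(-5Z)\to0
\]
and the vanishing theorem give $I_5=aI_3+bI_3\subset\m^2$.

By vanishing and Riemann--Roch, $\dim\O_X/I_k=p_g+\binom k2\kappa$. Multiplication by $a$ embeds $\O_X/I_1$ in $I_2/I_3$, so $p_g\le2\kappa$. Also $\m^{p_g}\subset I_1$, hence $\m^{2p_g}\subset I_2$, which bounds $\kappa$ in embedding dimension $3$. The bound on $\mu$ follows from $\chi\le n+1$.
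\end{proof}

\begin{theorem}\label{algo}
There is an algorithm which decides whether a given minimal, or minimal good, graph is a hypersurface graph, and which lists the possible values of $p_g$.
\end{theorem}

\begin{proof}
A good graph determines the graph of the minimal resolution. We may assume that the latter is numerically Gorenstein and is not a Dynkin diagram. By Lemma \ref{bounds} and finite determinacy, it suffices to examine polynomials of degree at most $\mu_0+1$ which have a singular point of Milnor number at most $\mu_0=23\kappa+n$ at the origin. They form a constructible set, defined over $\Q$ by rank conditions.

Take an irreducible locally closed piece of this set. Resolve its generic member, over a finite extension of the function field over which the exceptional components and their crossing points are defined. This computation is effective. It remains valid on a computable dense open subset, on which the graph and the Milnor number are therefore constant. Continue with the complement, which has smaller dimension. We obtain all the graphs which occur, together with $\mu$ and hence $p_g$.
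\end{proof}

A \emph{string} is a chain of consecutive vertices with $p=0$, $e=2$ and valency $2$, on which $Z$ has a constant coefficient $\zeta$. It is \emph{long} if it has more than $5\zeta$ vertices. Chen and Ishii \cite{CI} studied the insertion of $(-2)$-curves from the numerical point of view. We show that in a long string it preserves the hypersurface property.

\begin{theorem}\label{series}
Fix $g\ge1$, and let $\mathcal H_g$ be the set of minimal graphs of hypersurface singularities with $p_g=g$.

{\bf a)} Replacing a long string by a long string of any other length preserves $\mathcal H_g$.

{\bf b)} There is a finite, computable subset of $\mathcal H_g$ from which all of $\mathcal H_g$ is obtained by lengthening long strings.
\end{theorem}

\begin{proof}
a) Let $X$ realize $G$, and let $F_0,\dots,F_{l+1}$ be a long string, so that $l+1\ge5\zeta$. Contract $F_1,\dots,F_l$. We get a singular point $uv=w^{l+1}$, at which we may take $F_0$ and $F_{l+1}$ to be the $u$-axis and the $v$-axis. Near this point, the image $D$ of the divisor $5Z$ is the subspace $\{uv=w^{5\zeta}=0\}$.

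Let $l'+1\ge5\zeta$. From a thin neighborhood of the exceptional curve, cut out a neighborhood of this point. Glue in the corresponding piece of $uv=w^{l'+1}$, using the coordinates $(u,w)$ along $F_0$ and $(v,w)$ along $F_{l+1}$. The complex space $D$ is unchanged. Resolving the new point gives the graph $G'$ in which the string has the new length.

Extend $Z$ by the coefficient $\zeta$ along the new string. The resulting positive cycle $Z'$ satisfies the adjunction equations of $G'$. It is anti-nef and $Z'^2=-\kappa<0$, so $G'$ is negative definite. By \cite{G}, the new curve contracts to a singularity $X'$. Since the contracted points are rational, the vanishing theorem gives
\[
\O_X/I_5\simeq H^0(\O_D)\simeq\O_{X'}/I_5',\qquad p_g(X)=h^1(\O_D)=p_g(X').
\]
By Lemma \ref{bounds}, $X$ and $X'$ have the same embedding dimension.

b) By Lemma \ref{bounds}, $\kappa$ is bounded on $\mathcal H_g$. All the bounds which follow are effective. Call a vertex \emph{special} unless $p=0$ and $e=2$. We have $\kappa=\sum Z_B\,(K\cdot B)$, where $K\cdot B=e_B+2p_B-2$ is positive on the special vertices and zero on the others. So the number of special vertices, their weights and their coefficients are bounded. By the adjunction equations, so are their valencies and the coefficients of their neighbors.

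The other vertices form a bounded number of Dynkin diagrams. Let $(c_{il})$ be the inverse Cartan matrix of one of them. On it $Z_l=\sum_is_ic_{il}$, where $s_i\ge0$ is non-zero only for the neighbors of special vertices. For all Dynkin diagrams $c_{il}\le c\,c_{ii}$ with an absolute constant $c$; one may take $c=2$ in types $A$ and $D$. Since $s_ic_{ii}\le Z_i$, we get $Z_l\le c\sum_{s_i>0}Z_i$. So all the coefficients are bounded.

Remove the special vertices and the vertices of valency different from $2$. Their number is bounded, and there remains a bounded number of chains. Along each chain the coefficients form an arithmetic progression of bounded integers. So each chain has bounded length or is a long string. By a), we may shorten the long strings to $5\zeta+1$ vertices. This leaves finitely many candidates, to which Theorem \ref{algo} applies.
\end{proof}

In the numerically Gorenstein setting of \cite{PS}, some self-intersections may take infinitely many values. For hypersurfaces these exceptions disappear.

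\begin{corollary}
Fix an unweighted graph and the genera of its vertices. Only finitely many choices of self-intersections make it the minimal graph of a hypersurface singularity.
\end{corollary}

\begin{proof}
By \cite[Theorem 4.1]{PS}, the coefficients of $Z$ are at most some constant $M$. The multiplicity is at most $M+2$, by Lemma \ref{laufer}. The anti-nef cycles $Z$ and $MZ_{\max}$ satisfy $Z\le MZ_{\max}$, so $\kappa\le M^2(M+2)$. Finally, $e_B\le\kappa+2$ for all $B$.
\end{proof}

Our results leave the following questions open.

$\bullet$ The trees of Theorem \ref{main} are very large compared with the equations of $V$. Is the recognition problem NP-hard for trees of rational curves?

$\bullet$ Does Theorem \ref{main} hold with integral homology sphere links?

$\bullet$ Does the recognition problem reduce in polynomial time to the solvability of polynomial systems, conversely to Theorem \ref{hard}?

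\end{document}
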